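\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}

\begin{document}

\title{An integral test for the speed of a spatial epidemic in dimension $d\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which contact distributions give a finite speed to a spatial epidemic (susceptible-infected-recovered) on $\Z^d$, $d\ge2$. The answer is an integral test with exponent $2/(d+1)$. When the integral converges we prove a shape theorem, and when it diverges we prove superlinear growth in every direction. The test also applies to long-range first passage percolation and to distances in long-range percolation. The proof combines dynamic renormalization for a locally dependent random graph with an induction on the length of contacts.
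\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

In the spatial epidemics of Mollison (1972, 1977), an individual lives at each site of $\Z^d$. Once infected, it sends out germs for a random time $T$, after which it is immune. The displacement of a germ has a law $J$, called the contact distribution. The case $T=\infty$ is the \emph{simple epidemic}, or long-range first passage percolation. The basic question about these models is for which $J$ the infection advances at a finite speed. For the simple epidemic on the line, Mollison (1972) found that the condition is a finite variance.

In higher dimensions, Chatterjee and Dey (2016) studied the simple epidemic with $J(y)=|y|^{-s+o(1)}$. They proved linear growth for $s>2d+1$ and superlinear growth for $s<2d+1$. For epidemics with recovery, shape theorems were obtained when $J$ has finite range: by Cox and Durrett (1988) and Zhang (1993) in the plane, and by Andjel, Chabot and Saada (2015) for nearest neighbor contacts in dimension $d\ge3$.

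When $T$ is constant, the question is close to that of distances in long-range percolation. These distances are linear for $s>2d$ (Berger, 2004; a shape theorem is in B\"aumler, 2023b). They are sublinear when $J(y)\asymp|y|^{-2d}$ (Ding and Sly, 2013; B\"aumler, 2023a). For a related continuum growth model, Gou\'er\'e and Marchand (2008) derived a sufficient condition for linear growth from the theory of greedy lattice animals (Martin, 2002). It does not match the natural necessary moment condition. As far as we know, no necessary and sufficient condition has been obtained for any of these models in dimension $d\ge2$.

Here we give such a condition. With $\bar J(r)=\sum_{|y|\ge r}J(y)$, the speed is finite if and only if
\begin{equation}\label{eq:test}
\cI:=\int_1^\infty\Big(r^d\,\bar J(r)\,E(T\wedge r)\Big)^{2/(d+1)}\,\frac{dr}r<\infty .
\end{equation}
We ask that $J$ have the symmetries of the lattice and charge the nearest neighbors, but we need no regularity of its tail. For $d=1$ and $T=\infty$, \eqref{eq:test} would be Mollison's variance condition. For $d\ge2$ it is not a moment condition.

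The exponent has the following heuristic origin. A contact of length $r$ is worth a detour of extra length $r$. On a journey of length $r/\eps$, such detours cover a lens of volume $r^d\eps^{-(d+1)/2}$. This lens contains a usable contact when $\eps$ is of the order of the integrand in \eqref{eq:test}. Each dyadic scale should therefore multiply the speed by a factor $1+\eps$.

With recovery, a long contact is useful only if the infection can reach its starting point and go on from its end point. To deal with this we take up the main idea of Andjel, Chabot and Saada (2015). The dynamic renormalization of Barsky, Grimmett and Newman (1991) and Grimmett and Marstrand (1990) can be run on the oriented, locally dependent graph of the epidemic. Travel times can then be measured between nearby sites connected to infinity in both directions. We extend this method to unbounded contacts. The two inductions on scales that produce \eqref{eq:test} are the new part of the argument.

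Section \ref{sec:model} contains the definitions and the results. Section \ref{sec:perc} establishes the percolation estimates. In Section \ref{sec:shape} we prove the two halves of the test and the shape theorem. The dynamic renormalization is carried out in Appendix \ref{sec:app}.

\section{The set-up: definitions and results}\label{sec:model}

Let $d\ge2$ and let $o$ be the origin. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the supremum norm, $B_x(n)=\{y\in\Z^d:\|y-x\|\le n\}$ and $B(n)=B_o(n)$. The contact distribution $J$ is a probability on $\Z^d\setminus\{o\}$. It is invariant under permutations and sign changes of the coordinates, and $J({\rm e}_1)>0$. The durations $T_x$, $x\in\Z^d$, are independent copies of a variable $T\in[0,\infty]$ with $P(T=0)<1$.

Fix $\lambda>0$. For each $x$ and $y$, the \emph{germs} from $x$ to $x+y$ are the points in $[0,T_x)$ of an independent Poisson process of rate $\lambda J(y)$. Their times are counted from the moment $x$ is infected. The oriented bond $(x,x+y)$ is \emph{open} if there is such a germ. Its passage time $w(x,x+y)$ is the time of the first germ, and is $\infty$ if there is none. The travel time $\tau(x,x')$ is the infimum of the total passage time over oriented paths from $x$ to $x'$. If only $o$ is infected at time $0$, the set of sites that are infected or immune at time $t$ is
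\[
H_t=\{x:\tau(o,x)\le t\}.
\]
The epidemic \emph{survives} if $\bigcup_tH_t$ is infinite. We denote by $\lambda_c$ the infimum of the rates for which survival has positive probability.

For $R\ge1$, the \emph{$R$-truncated} epidemic keeps only the germs with displacement $\|y\|\le R$ and time less than $R$. Let $\lambda^*\ge\lambda_c$ be the infimum of the rates for which some truncated epidemic survives with positive probability. For the simple epidemic $\lambda^*=0$, because the nearest neighbor bonds of the truncation are then open independently, with probability tending to $1$ as $R\to\infty$. We also have the following.

\begin{proposition}\label{prop:trunc}
If $E(T)<\infty$ and $\bar J(r)=o(r^{-d})$, then $\lambda^*=\lambda_c$.
\end{proposition}

For independent non-oriented bonds, results of this kind are due to Meester and Steif (1996) and B\"aumler (2023b). We can now state our main result.

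\begin{theorem}\label{th:main}
(i) Assume $\cI<\infty$. For every $\lambda$ there is a constant $C$ such that a.s.\ $H_t\subset B(Ct)$ for $t$ large enough.

(ii) Assume $\cI<\infty$ and $\lambda>\lambda^*$. There is a deterministic compact convex set $\cD$, with $o$ in its interior, such that a.s.\ on survival $H_t/t\to\cD$ in Hausdorff distance. If $T=\infty$ a.s., then for all $\eps>0$, a.s.\ for $t$ large enough,
\[
(1-\eps)t\cD\cap\Z^d\subset H_t\subset(1+\eps)t\cD .
\]

(iii) Assume $\cI=\infty$ and $\lambda>\lambda^*$. Then a.s.\ on survival, for every $M$,
\[
\sup_{|x|\le Mt}{\rm dist}(x,H_t)=o(t)\qquad\text{as }t\to\infty .
\]
\end{theorem}

For the simple epidemic the theorem covers every $\lambda>0$ and every $J$. When $E(T)<\infty$, it covers all $\lambda>\lambda_c$ as soon as $\bar J(r)=o(r^{-d})$. This last condition holds whenever $\cI<\infty$, and also for many $J$ with $\cI=\infty$. In the remaining cases we do not decide whether $\lambda^*=\lambda_c$, and (ii) and (iii) say nothing about $\lambda\le\lambda^*$.

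\begin{remark}
Let $J(y)\asymp|y|^{-2d-1}(\log(2+|y|))^{-a}$ and $T=\infty$. The speed is then finite exactly when $a>(d+1)/2$. Since $J$ has a moment of order $d+1$ as soon as $a>1$, this moment is not sufficient. If $E(T)<\infty$ and $J(y)\asymp|y|^{-2d}(\log(2+|y|))^{-a}$, the threshold is again $a=(d+1)/2$.

The contact process with kernel $J$ is dominated by the simple epidemic, so (i) bounds its speed as well. The shape theorem for that process, expected by Bethuelsen and Namugera (2026), is not treated here.
\end{remark}

\begin{corollary}\label{cor:lrp}
Consider long-range percolation on $\Z^d$, where $\{x,x+y\}$ is open with probability $1-e^{-\lambda J(y)}$. Assume that $\bar J(r)=o(r^{-d})$ and that $\lambda$ is strictly above the critical value. Let $\rho(o,x)\in[0,\infty]$ be the graph distance. Then, a.s.\ when the cluster of $o$ is infinite,
\[
\liminf_{|x|\to\infty}\frac{\rho(o,x)}{|x|}>0
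\quad\Longleftrightarrow\quad
\int_1^\infty\big(r^d\bar J(r)\big)^{2/(d+1)}\frac{dr}r<\infty .
\]
\end{corollary}

We will use the test in dyadic form. Put $\alpha=2/(d+1)$ and $S_k=\{y:2^k\le|y|<2^{k+1}\}$, and let
\[
p_k=2^{kd}J(S_k)E(T\wedge2^k),\qquad \bar p_k=2^{kd}\bar J(2^k)E(T\wedge2^k).
\]
The function $r\mapsto E(T\wedge r)$ is increasing and concave. Hence $\cI<\infty$ is equivalent to $\sum\bar p_k^\alpha<\infty$, and $p_k\le\bar p_k\le\sum_{j\ge k}2^{-d(j-k)}p_j$. Since $\alpha\le1$, this gives
\begin{equation}\label{eq:dyadic}
\cI<\infty\iff\sum_k\bar p_k^\alpha<\infty\iff\sum_kp_k^\alpha<\infty .
\end{equation}
The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Percolation estimates}\label{sec:perc}

We call $T_x$, together with the Poisson processes of germs leaving $x$, the \emph{data} of $x$. The data of different sites are independent, but the bonds leaving one site are not. We write $x\to y$ if there is an open path from $x$ to $y$.

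\begin{remark}\label{rk:fkg}
Passage times are decreasing functions of the independent durations and Poisson processes. The Harris--FKG inequality therefore holds: increasing events are positively correlated, and so are decreasing events. In particular, if $k$ increasing events have equal probabilities and their union has probability at least $1-\eps$, then each has probability at least $1-\eps^{1/k}$. We refer to this as the square root trick.
\end{remark}

Our first lemma extracts independent bonds from an increase of the rate. It is a quantitative long-range version of the sprinkling lemma of Andjel, Chabot and Saada (2015). We realize the germs of rate $\lambda_1>\lambda_0$ as those of rate $\lambda_0$ together with \emph{additional} germs.

\begin{lemma}\label{lem:sprinkle}
Let $0<\lambda_0<\lambda_1$ and $1\le R<\infty$. Let $0\le J'(y)\le(\lambda_1-\lambda_0)J(y)$ and $t_y>0$ satisfy $\sum_yJ'(y)t_y\le1$. On an enlarged probability space there are independent Bernoulli variables $\xi(x,x+y)$, with parameters
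\[
q(y)=\tfrac16J'(y)\,E\big[(T\wedge t_y)e^{-\lambda_0(T\wedge R)}\big],
\]
which have the following two properties. They are independent of the set of open bonds of the $R$-truncated epidemic of rate $\lambda_0$. If $\xi(x,x+y)=1$, there is an additional germ from $x$ to $x+y$ before time $T_x\wedge t_y$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:sprinkle}]
It is enough to treat one site $x$. Thin the additional germs to the rates $J'(y)$, and let $\chi_y$ indicate that one of them goes to $x+y$ before time $T_x\wedge t_y$. Given $T_x=t$, the $\chi_y$ are independent, with parameters
\[
g_y(t)=1-e^{-J'(y)(t\wedge t_y)}\ge\tfrac12J'(y)(t\wedge t_y).
\]
Condition on the numbers of truncated germs of rate $\lambda_0$ sent to each site, and on finitely many $\chi_{y'}$ with $y'\ne y$. The likelihood of $T_x=t$ is then an increasing function of $t$ multiplied by
\[
h(t)=\exp\Big(-\lambda_0(t\wedge R)-\sum_{y'}J'(y')(t\wedge t_{y'})\Big).
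\]
Since $g_y$ is increasing, the conditional probability that $\chi_y=1$ is at least $E[g_y(T)h(T)]/E[h(T)]\ge q(y)$. We obtain the $\xi$'s by revealing the $\chi_y$ one at a time and thinning them.
\end{proof}

The next theorem is the output of the dynamic renormalization. It is proved in Appendix \ref{sec:app}.

\begin{theorem}\label{th:box}
Assume either that $\lambda_1>\lambda^*$, or that $\lambda_1>\lambda_c$, $E(T)<\infty$ and $\bar J(r)=o(r^{-d})$. There are $R$, $h_0$ and $c>0$ such that the $R$-truncated epidemic of rate $\lambda_1$ satisfies
\[
P(x\to y\text{ within }\Lambda)\ge c
\]
for every $h\ge h_0$, every rectangular box $\Lambda$ whose sides have lengths in $[h,h^3]$, and all $x,y\in\Lambda$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:trunc}]
For $\lambda_1>\lambda_c$, Theorem \ref{th:box} shows that a truncated epidemic of rate $\lambda_1$ reaches any distance with probability at least $c$. Hence $\lambda^*\le\lambda_1$.
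\end{proof}

In the rest of this section we assume $\lambda>\lambda^*$. We fix $\lambda_1\in(\lambda^*,\lambda)$ and $R$ as in Theorem \ref{th:box}. The open bonds of the $R$-truncated epidemic of rate $\lambda_1$ are called \emph{short}; each has passage time at most $R$. Let $D(x,y)$ be the least number of bonds in a short path from $x$ to $y$. We write $x\Rightarrow n$ if a short path goes from $x$ to the complement of $B_x(n)$, and $n\Rightarrow x$ if a short path goes from that complement to $x$. The \emph{backbone} is
\[
\cB=\{x:\ x\Rightarrow n\text{ and }n\Rightarrow x\text{ for all }n\}.
\]
By Theorem \ref{th:box} and the FKG inequality, $P(o\in\cB)>0$.

\begin{proposition}\label{prop:backbone}
There are $C,c>0$ such that, for $n\ge1$ and $\|x-y\|\le n$, each of the following events has probability at most $C\exp(-n^c)$:

(i) $B_x(n)\cap\cB=\emptyset$;

(ii) $x\Rightarrow n$, $n\Rightarrow y$ and $D(x,y)>Cn$;

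(iii) $x\Rightarrow n$ and $D(x,b)>Cn$ for all $b\in\cB$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:backbone}]
All paths in this proof are short. Say that $z\in\Z^d$ is \emph{good} at scale $L$ if:

(a) some site of $B_{Lz}(L)$, called a core, has paths to and from the complement of $B_{Lz}(5L)$;

(b) whenever $x,y\in B_{Lz}(2L)$, $x$ has a path to the complement of $B_{Lz}(3L)$, and $y$ has a path from that complement, we have $x\to y$ within $B_{Lz}(3L)$.

By ergodicity, $\cB$ meets $B(L)$ with probability tending to $1$, which takes care of (a). For (b) we make independent attempts in nested shells, as do Andjel, Chabot and Saada (2015). Take $z=o$, $h=\lfloor\sqrt L\rfloor$, $\Lambda_j=B(2L+jh)$ and $A_j=\Lambda_j\setminus\Lambda_{j-1}$ for $1\le j\le h$. Fix $x,y\in B(2L)$. Attempt $j$ is \emph{available} if both of the following hold:
\begin{itemize}
\item $x$ reaches some $U\in A_j$ through bonds leaving sites of $\Lambda_{j-1}$;
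\item there are $V\in A_j$ and $v\in\Lambda_{j-1}$ with $\|v-V\|\le R$, $J(v-V)>0$ and $v\to y$ within $\Lambda_{j-1}$.
\end{itemize}
Availability and the choice of $U,V,v$ depend only on the data in $\Lambda_{j-1}$. The attempt succeeds if $U\to V$ within $A_j$ and $(V,v)$ is short, and this depends only on the data in $A_j$. Any two sites of $A_j$ are linked by at most three overlapping boxes to which Theorem \ref{th:box} applies. By the FKG inequality, an available attempt therefore succeeds with conditional probability at least $c$. If $x,y$ violate (b), all $h$ attempts are available and fail. Thus (b) fails with probability at most $CL^{2d}(1-c)^h$.

The good sites form a field whose range of dependence does not depend on $L$. By Liggett, Schonmann and Stacey (1997), such a field dominates Bernoulli site percolation with a parameter that tends to $1$ with the probability of being good. Let $\mathcal G$ be the infinite cluster of the dominated percolation, and call a component of its complement for $\|\cdot\|$-adjacency a \emph{hole}. We fix $L\ge R$ so large that two classical Peierls estimates hold (see Antal and Pisztora, 1996):
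\begin{itemize}
\item a given site lies in a hole of diameter at least $n$ with probability at most $Ce^{-cn}$;
\item two given sites at distance at most $n$ lie in $\mathcal G$ and are at graph distance more than $Cn$ in $\mathcal G$ with probability at most $Ce^{-cn}$.
\end{itemize}

By (a) and (b), cores of adjacent good sites are joined in both directions by paths of at most $CL^d$ bonds. So the cores of $\mathcal G$ belong to $\cB$, and (i) follows.

For (ii), we may assume that the holes at $x/L$ and $y/L$ (rounded to $\Z^d$) have diameter at most $n^{1/(2d)}$. A self-avoiding path witnessing $x\Rightarrow n$ then visits $B_{Lz}(L)$, for some $z\in\mathcal G$, within its first $C\sqrt n$ bonds. By (b) it can be continued to a core of $z$. The same holds for $y$, backwards, and the second Peierls estimate joins the two cores. Finally, (iii) follows from (i), (ii) and a union bound over $y\in B_x(n)$.
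\end{proof}

In particular, a.s.\ any two sites of $\cB$ are joined by a short path.

\begin{lemma}\label{lem:origin}
A.s.\ on survival, $o\to\cB$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:origin}]
Reveal the data of the sites in the order in which they are infected. On survival, it happens infinitely often that the next site $y$ lies outside the smallest box containing the sites already revealed. Then $y$ belongs to a coordinate half-space in which nothing has been revealed. By Theorem \ref{th:box}, with conditional probability at least $c$ it starts an infinite short path in this half-space. In that case $y\to\cB$ a.s., by Proposition \ref{prop:backbone}(iii). We conclude by L\'evy's zero-one law.
\end{proof}

\section{The integral test and the shape theorem}\label{sec:shape}

\subsection{Travel times on the backbone and radial limits}

Assume $\lambda>\lambda^*$. Let $a(x)$ be the site of $\cB$ closest to $x$, ties being broken by a translation invariant rule, and set
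\[
\widehat\tau(x,y)=\tau(a(x),a(y))\le R\,D(a(x),a(y)).
\]
Proposition \ref{prop:backbone} and a union bound give, for $n\ge|x-y|$,
\begin{equation}\label{eq:tail}
P\big(|a(x)-x|>n\big)+P\big(D(a(x),a(y))>Cn\big)\le C\exp(-n^c).
\end{equation}

\begin{lemma}\label{lem:mu}
There is a seminorm $\mu$ on $\R^d$, invariant under the symmetries of the lattice, such that $E\widehat\tau(o,nx)/n\to\mu(x)$ for $x\in\Z^d$, and a.s.
\[
\widehat\tau(o,x)=\mu(x)+o(|x|)\qquad\text{as }|x|\to\infty .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:mu}]
The array $\widehat\tau$ is stationary, ergodic under each nonzero translation and integrable, and it satisfies the triangle inequality. By Kingman's subadditive ergodic theorem, $\widehat\tau(o,nx)/n$ converges a.s.\ and in $L^1$ to a constant $\mu(x)$. The function $\mu$ is subadditive, positively homogeneous and at most $C|x|$. By \eqref{eq:tail} it does not depend on the tie-breaking rule, so it has the lattice symmetries. It therefore extends to a seminorm on $\R^d$.

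By \eqref{eq:tail} and the Borel--Cantelli lemma, a.s.\ for $n$ large enough,
\[
\widehat\tau(x,y)\le C(|x-y|+\sqrt n)\qquad\text{for all }x,y\in B(n).
\]
Given $\delta>0$, every large $x$ is within distance $\delta|x|$ of an integer multiple of one of finitely many lattice vectors. The last two facts and the radial limits give the uniform statement.
\end{proof}

By symmetry, $\mu$ is either a norm or identically zero. The next two subsections decide between these cases.

\subsection{The divergent case}

\begin{proposition}\label{prop:div}
If $\lambda>\lambda^*$ and $\cI=\infty$, then $\mu\equiv0$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:div}]
Fix $V>0$. We show that $\mu(x)\le|x|/V$. Constants may depend on $V$, and the scales $2^k$ that we use are large compared with all of them.

\emph{Step 1: independent long bonds.} Let $\eta=1\wedge(32dV)^{-1}$. For $y\in S_k$ with $k\ge k_0$, set
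\[
t_y=\eta2^k,\qquad J'(y)=(\lambda-\lambda_1)J(y)/\max(1,p_k),
\]
and set $J'(y)=0$ for the other $y$. Then $J'(S_k)\le C2^{-kd}$. Since $d\ge2$, we have $\sum_yJ'(y)t_y\le1$ for $k_0$ large. Lemma \ref{lem:sprinkle}, applied to the rates $\lambda_1<\lambda$, provides \emph{long} bonds that are independent of each other and of the short bonds. Their probabilities $q(y)$ have the lattice symmetries, and
\begin{equation}\label{eq:q}
\sum_{y\in S_k}q(y)\ge c\,(p_k\wedge1)\,2^{-kd}.
\end{equation}
Give cost $R$ to each short bond, and cost $\eta2^k$ to each long bond of \emph{level} $k$, that is, with displacement in $S_k$. These costs bound the passage times from above.

\emph{Step 2: attaching a long bond to the backbone.} For $z,y\in\Z^d$, let $b$ be the first site of $B_z(m)$, in lexicographic order, such that $b\in\cB$ and $b+y\in\cB$. If there is none, put $b=z$. Call $(b,b+y)$ the bond of $(z,y)$.

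As $|y|\to\infty$, the probability that there is no such site tends to $P(\cB\cap\cB'\cap B(m)=\emptyset)$, where $\cB'$ is an independent copy of $\cB$. This holds because $\cB$ is a translation equivariant function of i.i.d.\ data. By ergodicity, the limit tends to $0$ as $m\to\infty$.

Suppose that the bond of $(z,y)$ is present, with $y\in S_k$ and $r=2^k$. We go from $a(z)$ to $a(z+y)$ through this bond if both its ends are in $\cB$, and by short bonds only otherwise. Let $M(z,y)$ be the cost of this passage; it is a function of the short bonds. By Proposition \ref{prop:backbone}, \eqref{eq:tail} and the Cauchy--Schwarz inequality,
\[
EM(z,y)\le\eta r+C(m)+Cr\,P(\text{there is no such site})^{1/2}.
\]
We fix $m$ so that, for all large $k$,
\begin{equation}\label{eq:M}
EM(z,y)\le r/(8dV).
\end{equation}

\emph{Step 3: adding one level.} Let $\sigma(x,x')$ be the least cost from $a(x)$ to $a(x')$ using the short bonds and the long bonds of some levels less than $k$. Let $\sigma'$ be the least cost when level $k$ is also allowed. Suppose that $p_k>0$ and that
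\begin{equation}\label{eq:ind}
E\sigma(x,x')\le|x-x'|/v+A\qquad\text{for all }x,x',
\end{equation}
with $v\le V$ and $A\le r/(32dV)$. Put $\eps=c_1(p_k\wedge1)^\alpha$ and $\Delta=r/\eps$, where $c_1\le1/(128d)$ is chosen below.

First let $\Delta/2\le|x'-x|\le2\Delta$, and put $u=(x'-x)/|x'-x|$ and $\kappa^2=1/(48d)$. A \emph{candidate} is a pair $(z,y)\in(2m+1)\Z^d\times S_k$ such that
\[
\frac\Delta8\le\langle z-x,u\rangle\le\frac\Delta4,\qquad
{\rm dist}(z,x+\R u)\le\kappa\sqrt{r\Delta},\qquad
\langle y,u\rangle\ge\frac rd .
\]
The inequality $\sqrt{s^2+t^2}\le s+t^2/(2s)$ shows that every candidate satisfies
\begin{equation}\label{eq:gain}
|z-x|+|x'-z-y|\le|x'-x|-\frac rd+12\kappa^2r+32\eps r\le|x'-x|-\frac r{2d}.
\end{equation}
There are at least $c\Delta(r\Delta)^{(d-1)/2}=cr^d\eps^{-(d+1)/2}$ choices of $z$. Every $y\in S_k$ has an image under a lattice symmetry whose scalar product with $u$ is at least $|y|/d$. So, by \eqref{eq:q}, the sum of $q(y)$ over all candidates is at least $c(p_k\wedge1)\eps^{-(d+1)/2}$. We choose $c_1$ so that this is at least $1$.

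Distinct candidates have distinct bonds. Given the short bonds and the lower levels, these bonds are present independently, with probabilities $q(y)$. Hence the set of candidates whose bond is present is independent of $\sigma$ and of the $M(z,y)$, and it is nonempty with probability at least $1/2$. When it is nonempty, we travel through its first element. From \eqref{eq:M}, \eqref{eq:ind} and \eqref{eq:gain},
\[
E\sigma'(x,x')\le\frac{|x'-x|}v+2A-\frac12\Big(\frac r{2dv}-\frac r{8dV}\Big)
\le\frac{|x'-x|}v-\frac r{8dv}.
\]

Any segment of length at least $\Delta$ can be cut into pieces with lengths in $[3\Delta/4,3\Delta/2]$. Rounding the cut points to $\Z^d$ adds at most $\sqrt d$ to each length, which is negligible compared with $r$. For a segment shorter than $\Delta$ we use \eqref{eq:ind} directly. In both cases we obtain \eqref{eq:ind} for $\sigma'$, with the new constants
\begin{equation}\label{eq:new}
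v'=\frac v{1-\eps/(32d)},\qquad A'=A+\frac rv .
\end{equation}

\emph{Step 4: iteration.} By \eqref{eq:tail}, \eqref{eq:ind} holds for the short bonds alone, with some constants $v_0,A_0$. In \eqref{eq:new} we have $A'\le C2^k$. There is thus an integer $g$ such that the condition on $A$ in Step 3 is preserved whenever successive levels differ by at least $g$. By \eqref{eq:dyadic}, the series $\sum(p_k\wedge1)^\alpha$ diverges along some residue class modulo $g$. We add the levels of this class one by one, starting from a large one and skipping those with $p_k=0$. After finitely many steps $v>V$. Since $\widehat\tau\le\sigma$, Lemma \ref{lem:mu} gives $\mu(x)\le|x|/V$.
\end{proof}

\subsection{The convergent case}

In this subsection $\cI<\infty$ and $\lambda>0$ is arbitrary. Let $w^+=w\wedge1$ on nearest neighbor bonds and $w^+=w$ on the other bonds. Let $\tau^+\le\tau$ be the corresponding travel time, and let $\tau_k$ be its version using only bonds of length less than $2^k$.

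We need a disjoint occurrence inequality. Its proof is the splitting argument of van den Berg and Kesten (1985); compare also Kuulasmaa (1982).

\begin{lemma}\label{lem:bk}
Let $\Gamma_0,\dots,\Gamma_n$ be families of self-avoiding paths. Let $S$ be the infimum of $\sum_iw^+(\gamma_i)$ over the choices $\gamma_i\in\Gamma_i$ for which no site is the starting point of bonds of two different $\gamma_i$. Then $S$ is stochastically larger than a sum of independent variables distributed as $\inf_{\gamma\in\Gamma_i}w^+(\gamma)$, $0\le i\le n$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:bk}]
By a monotone limit we may assume that the families are finite. We treat the sites one at a time. Fix all data except those of $x$. The infimum then has the form $\min(s,f_0,\dots,f_n)$. Here $s$ comes from the choices that use no bond leaving $x$, and $f_i$ from those in which $\gamma_i$ uses one. Each $f_i$ is a decreasing function of the data of $x$, so the FKG inequality gives
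\[
P(\min_if_i>t)\ge\prod_iP(f_i>t).
\]
Giving each $\gamma_i$ its own independent copy of the data of $x$ therefore decreases the infimum stochastically. Dropping the constraint at $x$ decreases it further. When all sites have been treated, we are left with the independent sum.
\end{proof}

\begin{lemma}\label{lem:moment}
There are $k_0$ and a bounded increasing sequence $v_k\ge1$ such that, for all $k\ge k_0$ and $x\in\Z^d$,
\begin{equation}\label{eq:moment}
E\exp\big(2^{-k}(|x|-v_k\tau_k(o,x))\big)\le4 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:moment}]
Let $\eps_k=C_1p_k^\alpha$, where $C_1=C_1(\lambda,d)$ is chosen below. Take $k_0\ge1$ such that $\eps_k\le1/2$ for $k\ge k_0$. Choose $v_{k_0}\ge1$ so large that
\[
\sum_{0<|y|<2^{k_0}}E\exp\big(2^{-k_0}(|y|-v_{k_0}w^+(o,y))\big)\le\tfrac12 .
\]
The bonds of a self-avoiding path leave distinct sites, so their passage times are independent. Summing over paths gives \eqref{eq:moment} for $k_0$. Put $v_{k+1}=(1+\eps_k)v_k$. This sequence is bounded, by \eqref{eq:dyadic}.

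Assume \eqref{eq:moment} for $k$, and write $\theta=2^{-k-1}$, $\eps=\eps_k$ and $v=v_{k+1}$. Since $(1+\eps)/2\le3/4$, Jensen's inequality gives, for every $z$,
\begin{equation}\label{eq:piece}
Ee^{\theta(|z|-v\tau_k(o,z))}
=e^{-\theta\eps|z|}\,Ee^{\theta(1+\eps)(|z|-v_k\tau_k(o,z))}
\le4^{3/4}e^{-\theta\eps|z|}.
\end{equation}
If $p_k=0$, then $\tau_{k+1}=\tau_k$ and we are done. So let $p_k>0$. For $y\in S_k$ we have $\theta|y|\le1$, and
\[
Ee^{-\theta vw(o,y)}\le\lambda J(y)\int_0^\infty e^{-\theta s}P(T>s)\,ds\le2\lambda J(y)E(T\wedge2^k).
\]
Hence
\begin{equation}\label{eq:jump}
\sum_{y\in S_k}Ee^{\theta(|y|-vw(o,y))}\le2e\lambda\,p_k2^{-kd}.
\end{equation}

Let $x\ne o$ and $u=x/|x|$. Consider a self-avoiding path from $o$ to $x$ whose bonds have length less than $2^{k+1}$. It consists of $n\ge0$ bonds with displacements $y_1,\dots,y_n\in S_k$, separated by pieces with displacements $z_0,\dots,z_n$ that use only shorter bonds. Projecting on $u$, we get
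\[
|x|\le\sum_{i=0}^n|z_i|+\sum_{i=1}^n|y_i|-\sum_{i=0}^{n-1}\big(|z_i|-\langle u,z_i\rangle\big).
\]
We bound the supremum over the patterns $(z_0,y_1,\dots,y_n,z_n)$ by their sum, and apply Lemma \ref{lem:bk} to each pattern. The vector $z_n$ is determined by the others. With \eqref{eq:piece} and \eqref{eq:jump} we obtain
\begin{equation}\label{eq:series}
Ee^{\theta(|x|-v\tau_{k+1}(o,x))}\le4^{3/4}\sum_{n\ge0}\big(4^{3/4}\beta\big)^n,
\end{equation}
where
\[
\beta=2e\lambda\,p_k2^{-kd}\sum_{z\in\Z^d}e^{-\theta(|z|-\langle u,z\rangle+\eps|z|)} .
\]
The exponent in the last sum is $3$-Lipschitz in $z$, so the sum is comparable to the corresponding integral. The average of $e^{-s(1-\langle u,\omega\rangle)}$ over unit vectors $\omega$ is at most $Cs^{-(d-1)/2}$. The sum is therefore at most
\[
C\theta^{-d}\int_0^\infty s^{(d-1)/2}e^{-\eps s}\,ds=C'\,2^{kd}\eps^{-(d+1)/2}.
\]
Thus $\beta\le C\lambda p_k\eps_k^{-(d+1)/2}=C\lambda C_1^{-(d+1)/2}$, with $C$ depending only on $d$. We choose $C_1$ so that $\beta\le1/10$. The right side of \eqref{eq:series} is then less than $4$.
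\end{proof}

\begin{proposition}\label{prop:conv}
If $\cI<\infty$, there is $c>0$ such that a.s.\ $\tau^+(o,x)\ge c|x|$ for $|x|$ large enough. If moreover $\lambda>\lambda^*$, then $\mu$ is a norm.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:conv}]
Since $\tau^+(x,y)\le d\|x-y\|$, the proof of Lemma \ref{lem:mu} gives a.s.\ $\tau^+(o,x)=\mu^+(x)+o(|x|)$ for a seminorm $\mu^+$ with the lattice symmetries. It suffices to show that $\mu^+({\rm e}_1)>0$.

Let $v=\sup_kv_k$, $n=N2^k$ and $t=n/(8v)$. Suppose that some path from $o$ leaves $B(n)$ in time less than $t$. The expected number of bonds that start in $B(n)$, have length at least $2^k$ and have passage time less than $t$ is at most $CN^{d+1}\bar p_k$. If there is no such bond, then $\tau_k(o,x')<t$ for some $x'$ with $n<\|x'\|\le2n$.

For $k$ large, choose a set of sites, of cardinality bounded in terms of $v$ and $d$, such that each of these $x'$ is within $\ell^1$ distance $t$ of one of them, say $x''$. Then $\tau_k(o,x'')<2t$, so that $|x''|-v_k\tau_k(o,x'')\ge n/2$. By \eqref{eq:moment}, this happens for some $x''$ with probability at most $Ce^{-N/2}$.

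We fix $N$ large and let $k\to\infty$. As $\bar p_k\to0$, we get $P(\tau^+(o,2n{\rm e}_1)\ge t)\ge1/2$ for large $k$. Hence $\mu^+({\rm e}_1)\ge1/(16v)$. Finally $\widehat\tau(o,x)\ge\tau^+(o,x)-d\|a(o)\|-d\|a(x)-x\|$, so $\mu\ge\mu^+$.
\end{proof}

\subsection{Asymptotic shape for the epidemic}

It remains to show that sites outside the backbone are not reached early.

\begin{lemma}\label{lem:outer}
If $\cI<\infty$ and $\lambda>\lambda^*$, then a.s.\ $\liminf_{|x|\to\infty}\tau(o,x)/\mu(x)\ge1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:outer}]
The event that the lower limit is less than $1$ is increasing, and so is $\{o\in\cB\}$. By the FKG inequality it is enough to argue on $\{o\in\cB\}$, where $a(o)=o$.

Let $A=\max_{|x|=1}\mu(x)$ and let $\delta>0$ be small. By Proposition \ref{prop:conv} there is $K\ge1$ such that a.s.\ $H_{(A+1)n}\subset B(Kn)$ for large $n$. Let $n$ be a power of $2$, and put $s=\lfloor n^{1/20}\rfloor$ and $\ell=\lfloor s^{1/(2d)}\rfloor$. Call a bond \emph{timely} if its passage time is at most $(A+1)n$. For $y\in B(Kn)$, let $F_y$ consist of the first $s$ sites infected by the epidemic started from $y$, or of all of them if there are fewer. We claim that a.s.\ the following hold for $n$ large enough.

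(a) \emph{No timely bond starting in $B(2Kn)$ is longer than $\delta n$.} The expected number of such bonds is at most $Cn^d\bar J(\delta n)E(T\wedge n)$. This is summable over dyadic $n$, because $\sum\bar p_k<\infty$.

(b) \emph{For each $y\in B(Kn)$, at most one site of $F_y$ starts a timely bond longer than $n^{9/10}$.} Since $\bar p_k$ is bounded, a given site starts such a bond with probability at most $Cn^{1/10-9d/10}$. Reveal the data in the order of infection. We see that (b) fails with probability at most $Cn^ds^2n^{1/5-9d/5}$, which is summable over dyadic $n$.

(c) \emph{If $y\in B(Kn)$ and $F_y$ has $s$ elements, then $x'\Rightarrow\ell/4$ for some $x'\in F_y$.} Partition $\Z^d$ into cubes of side $\ell$. The set $F_y$ meets at least $\sqrt s$ of them. When the infection first enters a cube, no data of that cube have been revealed. By Theorem \ref{th:box}, the entry site then has a short path within the cube to distance more than $\ell/4$, with conditional probability at least $c$. So (c) fails with probability at most $Cn^d(1-c)^{\sqrt s}$.

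(d) \emph{If $x'\in B(2Kn)$ and $x'\Rightarrow\ell/4$, then $D(x',b)\le C\ell$ for some $b\in\cB$.} This follows from Proposition \ref{prop:backbone}(iii).

By (a) and (b), every $x'\in F_y$ with $\tau(y,x')\le(A+1)n$ satisfies
\begin{equation}\label{eq:near}
|x'-y|\le sn^{9/10}+\delta n\le2\delta n .
\end{equation}
Now let $n/2<|x|\le n$. We may assume that $\tau(o,x)\le An$, since otherwise $\tau(o,x)\ge\mu(x)$. Take a path from $o$ to $x$ of time at most $\tau(o,x)+1$. It stays in $B(Kn)$, and by (a) it contains a site $y$ with $3\delta n\le|y-x|\le4\delta n$. By \eqref{eq:near}, $x\notin F_y$. Hence $F_y$ has $s$ elements, all infected from $y$ within time $\tau(y,x)$. Then (c) and (d) give $b\in\cB$ with $|b-x|\le7\delta n$ and
\[
\tau(o,b)\le\tau(o,x)+1+CR\ell .
\]
Since $\tau(o,b)=\widehat\tau(o,b)=\mu(b)+o(n)$, we get $\tau(o,x)\ge\mu(x)-7A\delta n-o(n)$. As $\delta$ is arbitrary, the lemma follows.
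\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Part (i) follows from Proposition \ref{prop:conv}. Let $\lambda>\lambda^*$. On survival, $\tau(o,a(o))<\infty$ a.s.\ by Lemma \ref{lem:origin}. So Lemma \ref{lem:mu} and \eqref{eq:tail} give a.s.
\begin{equation}\label{eq:inner}
\tau(o,a(x))\le\mu(x)+o(|x|),\qquad |a(x)-x|\le\sqrt{|x|}\quad\text{for large }|x| .
\end{equation}
If $\cI=\infty$, then $\mu\equiv0$ by Proposition \ref{prop:div}, and \eqref{eq:inner} gives (iii).

If $\cI<\infty$, then $\mu$ is a norm, and we set $\cD=\{x\in\R^d:\mu(x)\le1\}$. By Lemma \ref{lem:outer}, $H_t\subset(1+\eps)t\cD$ for large $t$. By \eqref{eq:inner}, every point of $(1-\eps)t\cD$ is within distance $o(t)$ of $H_t$. This proves the Hausdorff convergence.

When $T=\infty$, the nearest neighbor passage times are exponential, so a.s.\ those in $B(n)$ are at most $(\log n)^2$ for large $n$. Then $\tau(a(x),x)=o(|x|)$, which gives the last statement of (ii).
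\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lrp}]
Take $T\equiv1$, so that the oriented bonds are open independently. A breadth-first exploration shows that the graph distances from $o$ have the same joint law as in the non-oriented model. In particular the critical values agree, and $\lambda>\lambda^*$ by Proposition \ref{prop:trunc}.

If the integral converges, we use $\rho\ge\tau$ and Proposition \ref{prop:conv}. Suppose that it diverges. The costs in the proof of Proposition \ref{prop:div} are at least $1$ per bond, so that proof and Lemma \ref{lem:mu} apply with $\rho$ in place of $\tau$. Thus $\rho(a(o),a(x))=o(|x|)$ a.s., and Lemma \ref{lem:origin} concludes.
\end{proof}

\appendix
\section{}\label{sec:app}

Here we prove Theorem \ref{th:box}. Seeds, sprinkling and steering are used as in Grimmett and Marstrand (1990) and Andjel, Chabot and Saada (2015). We weight the boundary of the explored set by $J$, which makes the argument insensitive to the range.

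The first hypothesis of the theorem reduces to the second. Indeed, we may replace $J$ and $T$ by their truncations, since below we only use that $J$ has mass at most $1$. So let $E(T)<\infty$ and $\bar J(r)=o(r^{-d})$, and fix $\lambda_0<\lambda_1$ at which survival has positive probability. The open bonds of rate $\lambda_0$ are called \emph{old}.

Let $N_0=N_0(d)$ be the integer specified at the end of the proof. For any $R$, apply Lemma \ref{lem:sprinkle} with $t_y=1$ and $J'(y)=\min(1,\lambda_1-\lambda_0)J(y)\mathbf 1_{\|y\|\le R}$. It shows that the $R$-truncated epidemic of rate $\lambda_1$ contains the $R$-truncated old bonds together with $N_0$ independent \emph{layers}. In each layer, the bonds with $\|y\|\le R$ are present independently with probabilities $\iota J(y)$. Here $\iota>0$ does not depend on $R$, because $E[(T\wedge1)e^{-\lambda_0T}]>0$.

A site $y$ is a \emph{seed} of a layer if all oriented nearest neighbor bonds of $B_y(m)$ belong to that layer. For $1\le i\le d$, $\sigma\in\{-1,1\}^d$ and $\omega=n/(10d)$, let
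\[
Z_{i,\sigma}=\{y:\ |\sigma_iy_i-n|\le\omega,\ \ -\omega\le\sigma_jy_j\le n+\omega\text{ for }j\ne i\}.
\]

\begin{lemma}\label{lem:target}
For every $\eps>0$ there are $m$, $n\ge m$ and $R$ such that, for all $i,\sigma$, the following holds with probability at least $1-\eps$. A path of $R$-truncated old bonds within $B(2n)$ goes from $B(m)$ to a site of $Z_{i,\sigma}$ that is a seed of a given layer.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:target}]
Let $\eps'>0$. By ergodicity, we can fix $m$ so that $B(m)$ reaches infinitely many sites by old bonds with probability at least $1-\eps'$. Since $n^dE(T)\bar J(\delta n)\to0$ for each $\delta>0$, there are $\delta_n\to0$ such that, with probability tending to $1$, no old bond starting in $B(n)$ is longer than $\delta_nn$.

On these two events, follow a path from $B(m)$ until its first site $y^*$ outside $B(n)$. There are $i,\sigma$ such that the sites of this path in $B_{y^*}(\omega)$ all lie in $Z_{i,\sigma}$. Among them are $M_n$ sites at mutual $\|\cdot\|$-distances more than $2m$, where $M_n\to\infty$ is deterministic.

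By the square root trick, for large $n$ and any given $i,\sigma$, the box $B(m)$ reaches $M_n$ such sites of $Z_{i,\sigma}$ within $B(2n)$ with probability at least $1-(2\eps')^{1/(d2^d)}$. These sites are seeds independently, with a positive probability that depends neither on $n$ nor on $R$. We take $\eps'$ small and then $n$ large. The probabilities for the truncated bonds converge as $R\to\infty$, so we finish by taking $R$ large.
\end{proof}

From now on all bonds are $R$-truncated, and $J_R$ is the restriction of $J$ to $B(R)$. We grow a finite set $\mathcal C$ of reached sites, and we only ever reveal the old bonds leaving sites of $\mathcal C$.

Suppose that $B_x(m)\subset\mathcal C$, and let $\Lambda=B_x(2n)$. A \emph{move} of type $(i,\sigma)$ from $x$ uses two layers that have not yet been examined in $B_x(3n)$. Let $F$ be the set of seeds of the first layer in $x+Z_{i,\sigma}$. We add to $\mathcal C$ the sites reached from $\mathcal C\cap\Lambda$ by one bond of the second layer followed by old bonds within $\Lambda\setminus\mathcal C$. We then add $B_y(m)$ for each $y\in F$ that now lies in $\mathcal C$. The move \emph{succeeds} if there is such a $y$.

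\begin{lemma}\label{lem:move}
Given the past, a move fails with probability at most $\eps^\gamma$, where $\gamma=\min(1,\iota/(\lambda_0E(T)))$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:move}]
Let $\mathcal C$ be the set before the move. Let $X$ be the set of sites of $\Lambda\setminus\mathcal C$ that are joined to $F$ by old bonds within $\Lambda\setminus\mathcal C$, including the sites of $F\setminus\mathcal C$. Put
\[
\Sigma=\sum_{z\in\mathcal C\cap\Lambda}J_R(X-z).
\]
Resample the old bonds leaving $\mathcal C$. The resulting configuration has the original law. Suppose that $F\cap\mathcal C=\emptyset$. A path from $B_x(m)$ to $F$ within $\Lambda$ must then use a bond from $\mathcal C\cap\Lambda$ to $X$, at its last exit from $\mathcal C$. Given $X$, Jensen's inequality shows that there is no such resampled bond with probability at least $e^{-\lambda_0E(T)\Sigma}$. Lemma \ref{lem:target} therefore yields
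\[
E\big[e^{-\lambda_0E(T)\Sigma};\,F\cap\mathcal C=\emptyset\big]\le\eps .
\]
The move fails only if $F\cap\mathcal C=\emptyset$ and the second layer has no bond from $\mathcal C\cap\Lambda$ to $X$. This has probability at most $E[e^{-\iota\Sigma};F\cap\mathcal C=\emptyset]$, which is at most $\eps^\gamma$ by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:box}]
Identify $\Z^2$ with a coordinate plane of $\Z^d$, and start with $\mathcal C=B_x(m)$. Say that $z\in\Z^2$ is \emph{reached} if $\mathcal C$ contains a box $B_y(m)$ with $\|y-x-nz\|\le2n$.

To examine the edge from a reached vertex $z$ to a neighbor $z'$, we make $2d$ successive moves, two for each value of $i$. Each move starts from the seed found by the previous one, and $\sigma$ always points towards $x+nz'$. Consider the distance $\rho_j$ to this point in coordinate $j$; initially $\rho_j\le3n$. After a successful move it is at most $\max(\rho_j-n,n)+\omega$ if $j=i$, and at most $\max(\rho_j,n)+\omega$ otherwise. So if all $2d$ moves succeed, every $\rho_j$ is at most $n+2d\omega\le2n$, and $z'$ is reached.

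All these moves take place in $B_{x+nz}(8n)$. We color the oriented edges of $\Z^2$ periodically, so that distinct edges of the same color have disjoint regions, and we assign $4d$ layers to each color. This defines $N_0$, which depends only on $d$. By Lemma \ref{lem:move}, each examination succeeds with conditional probability at least $1-2d\eps^\gamma$, and $\gamma$ does not depend on $\eps$. Hence, in any rectangle of $\Z^2$ containing the origin, the reached set dominates the cluster of the origin for Bernoulli bond percolation with this parameter.

Fix $\eps$ small. In a rectangle whose sides have lengths in $[h',h'^4]$, with $h'$ large, two given vertices are then connected with probability at least $1/2$. Indeed, a dual circuit or arc of length $k$ separating them passes within distance $k$ of one of them, unless $k\ge h'$. The usual Peierls sum is therefore small.

Now let $\Lambda$ be as in the theorem. Suppose first that $x$ and $y$ are at distance at least $10n$ from the complement of $\Lambda$, and that $y-x\in n\Z\,{\rm e}_i$ for some $i$. We run the construction in a coordinate plane containing ${\rm e}_i$, on the rectangle of those $z$ for which $B_{x+nz}(8n)\subset\Lambda$. With probability at least $1/2$, $B_x(m)$ is joined to $B_y(2n)$ within $\Lambda$. So there are two fixed sites, one in each of these boxes, that are joined within $\Lambda$ with probability at least $c$. Opening a bounded number of nearest neighbor bonds and using the FKG inequality, we get $P(x\to y\text{ within }\Lambda)\ge c$.

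Two arbitrary sites of $\Lambda$ are linked by at most $d$ such legs and a bounded number of nearest neighbor bonds. A last application of the FKG inequality completes the proof.
\end{proof}

\end{document}
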